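\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Vanishing loci of unramified symbols on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

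\begin{document}

\begin{abstract}
We determine the abelian varieties of dimension $g$ on which a cup product of $g$ classes of degree one modulo $\ell$ vanishes at the generic point, for $\ell=2$ and for $\ell=g=3$. In every family they are the zeros of a sequence of resultants. For $g\ge3$ this gives a dense collection of hypersurfaces in the Siegel moduli space, none of which is a Hodge locus. As an application, we obtain five-dimensional families of complex abelian threefolds whose Griffiths groups have $2$-torsion (resp.\ $3$-torsion).
\end{abstract}
\maketitle

\section{Introduction and statement of results}

A cohomology class on a smooth projective variety is said to {\it vanish generically} if it restricts to zero on a non-empty Zariski open set. With rational coefficients, the generalized Hodge conjecture predicts that this is decided by the Hodge structure. With finite coefficients there is no such prediction in degree at least $3$, and the question is already difficult for a complex abelian variety $A$ of dimension $g$. Here the basic classes are the {\it symbols}
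\begin{equation}\label{eqn:symbol}
\alpha_1\cup\dots\cup\alpha_g\in H^g(A,\Z/\ell),\qquad \alpha_1,\dots,\alpha_g\in H^1(A,\Z/\ell),
\end{equation}
where $\ell$ is a prime.

Earlier work gives sufficient conditions for such classes to survive. Bloch and Esnault \cite{BE} showed that $H^g(A,\Z/\ell)$ does not vanish generically if $A$ has good ordinary reduction at a prime above $\ell$. Farb, Kisin, and Wolfson \cite{FKW} reached the same conclusion for every $A$ and all but finitely many $\ell$. For an individual symbol, Gabber \cite[Appendix]{CT} proved that \eqref{eqn:symbol} does not vanish generically if $A=E_1\times\dots\times E_g$, the elliptic curves $E_i$ have algebraically independent $j$-invariants, and $\alpha_i$ is a non-zero class from $E_i$. Results of this kind underlie, for instance, Totaro's theorem that Chow groups modulo $2$ can be infinite \cite{To2}. They leave open the problem of locating the abelian varieties on which a given symbol does vanish.

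To make this precise, let $\H_g$ be the Siegel upper half-space and set $A_\tau:=\C^g/(\Z^g+\tau\Z^g)$. Take for $\alpha_i$ the character $n+\tau m\mapsto m_i\bmod \ell$ of the period lattice and define
\[
\cZ_{g,\ell}:=\left\{\tau\in\H_g:\ \alpha_1\cup\dots\cup\alpha_g\text{ vanishes generically on }A_\tau\right\}.
\]
For $g=2$, the Kummer sequence and the Lefschetz $(1,1)$-theorem show that $\cZ_{2,\ell}$ is a union of Humbert surfaces. For $g\ge3$, Hodge theory again supplies points of $\cZ_{g,\ell}$, such as those at which $\alpha_1$ and $\alpha_2$ come from a single elliptic curve. These loci have codimension at least $2$, however, and they are not the whole answer.

As an example, take $\ell=2$ and $\theta(z,\tau):=\sum_{n\in\Z^g}e^{\pi i n^T\tau n+2\pi i n^Tz}$. One has the classical identity
\begin{equation}\label{eqn:squares}
\sum_{\eps\in\{0,1\}^g}\theta\left(z+\tfrac\eps2,\tau\right)^2=2^g\,\theta(0,2\tau)\,\theta(2z,2\tau).
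\end{equation}
Along the hypersurface $\theta(0,2\tau)=0$, this is a zero of the Pfister form attached to the symbol, so the whole hypersurface lies in $\cZ_{g,2}$. Our first theorem shows that a symbol always vanishes along hypersurfaces if it vanishes at all. {\it Throughout the paper we assume that $\ell=2$ or $\ell=g=3$}, and we identify $\Z/\ell$ with $\mu_\ell$ by means of a primitive $\ell$-th root of unity $\zeta$.

\begin{theorem}\label{thm:purity}
Let $S$ be a noetherian scheme over $\Z[\frac1\ell,\zeta]$, let $\cA\to S$ be a projective abelian scheme of relative dimension $g$, and let $\alpha_1,\dots,\alpha_g\in H^1_{\textnormal{\'et}}(\cA,\Z/\ell)$. Then there are closed subschemes $Z_k\subseteq S$ $(k\in\N)$, each locally defined by a single equation, such that for every geometric point $s$ of $S$
\[
\alpha_1\cup\dots\cup\alpha_g\text{ vanishes generically on }\cA_s\quad\Longleftrightarrow\quad s\in\bigcup_{k\in\N}Z_k.
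\]
\end{theorem}

The equation of $Z_k$ is the resultant of the map \eqref{eqn:Nk} below. Theorem \ref{thm:purity} leads to the following description of $\cZ_{g,\ell}$. We call $\tau$ {\it Hodge generic} if the Hodge group of $A_\tau$ is $\Sp_{2g}$.

\begin{theorem}\label{thm:locus}
Let $g\ge3$. Then $\cZ_{g,\ell}$ is a countable union of irreducible hypersurfaces of $\H_g$, each lying above an algebraic hypersurface of $\Sp_{2g}(\Z)\backslash\H_g$. Moreover, the following hold.
\begin{enumerate}[leftmargin=*,label=\textnormal{(\arabic*)}]
\item The preimage of $\cZ_{g,\ell}$ under any non-constant holomorphic map from a disc to $\H_g$ is dense.
\item A very general point of each of the hypersurfaces is Hodge generic.
\item The hypersurfaces lie in infinitely many orbits of $\Sp_{2g}(\Z_{(\ell)})$.
\end{enumerate}
\end{theorem}

Thus $\cZ_{g,\ell}$ has the shape of a Noether--Lefschetz locus, although by (2) no additional Hodge tensor appears along any of its components. By (3), it is not exhausted by the prime-to-$\ell$ Hecke translates of finitely many hypersurfaces, such as the one given by \eqref{eqn:squares}. In Proposition \ref{prop:gabber} we deduce that the hypothesis in Gabber's theorem is sharp.

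In dimension $3$, generic vanishing produces algebraic cycles. Let $\Griff^2(X)$ denote the group of homologically trivial cycles of codimension $2$ on $X$ modulo algebraic equivalence. Torsion in Griffiths groups was found by Schoen \cite{Schoen}, with further examples due to Totaro \cite{To1}, Soul\'e--Voisin \cite{SV}, and Schreieder \cite{Schreieder}. Over $\C$, these constructions draw on torsion in integral cohomology, and abelian varieties have none.

\begin{theorem}\label{thm:griffiths}
Let $\ell\in\{2,3\}$ and let $\tau\in\cZ_{3,\ell}$ be Hodge generic. Then $\CH^2(A_\tau)$ contains an element of order $\ell$ which is homologically trivial but not algebraically trivial. In particular, $\Griff^2(A_\tau)$ has an element of order $\ell$ for very general $\tau$ on each of a dense collection of hypersurfaces in $\H_3$.
\end{theorem}

The proof of Theorem \ref{thm:purity} is the dimension count of Tsen and Lang \cite{Lang}, carried out in the critical case of a form of degree $\ell$ in exactly $\ell^g$ variables. On an abelian variety, the number of equations then equals the number of unknowns. We know a form of this size which detects the symbol only for the pairs $(g,\ell)$ above and for $g\le2$. We prove nothing for the remaining pairs, or for classes which are not symbols.

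Section \ref{sec:prelim} collects the facts that we use about norm forms, the Siegel space, and torsion cycles. In Section \ref{sec:purity}, we construct the resultants and prove Theorem \ref{thm:purity}. Theorems \ref{thm:locus} and \ref{thm:griffiths} are deduced in Section \ref{sec:main}, and Section \ref{sec:examples} treats two examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Norm forms of symbols}

Set $I:=\{0,\dots,\ell-1\}^g$. We define a form $N$ of degree $\ell$ in variables $X=(X_\eps)_{\eps\in I}$, with coefficients in $\Z[\zeta]$. For $\ell=2$, let
\[
N(X):=\sum_{\eps\in I}(-1)^{\eps_1+\dots+\eps_g}X_\eps^2.
\]
For $\ell=g=3$, let $U:=\operatorname{diag}(1,\zeta,\zeta^2)$, let $V$ be the permutation matrix of order $3$ with $UV=\zeta VU$, and put
\[
N(X):=\det(x_0)+\det(x_1)+\det(x_2)-\tr(x_0x_1x_2),\qquad x_r:=\sum_{i,j=0}^2X_{(i,j,r)}U^iV^j.
\]
In both cases $N$ is invariant under the action $X_\eps\mapsto t^\eps X_\eps$ of $t\in\mu_\ell^g$, where $t^\eps:=t_1^{\eps_1}\cdots t_g^{\eps_g}$. Indeed, for $\ell=3$ the first two factors act by simultaneous conjugation of the $x_r$, while a generator of the third multiplies $x_r$ by $\zeta^r$. Hence
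\begin{equation}\label{eqn:monomials}
\text{the indices in each monomial of $N$ sum to an element of $\ell\Z^g$.}
\end{equation}
Let $F$ be a field of characteristic different from $\ell$ containing $\zeta$, and let $a=(a_1,\dots,a_g)\in(F^\times)^g$. Choose $t_i\in\overline F$ with $t_i^\ell=a_i$. By \eqref{eqn:monomials}, the form
\[
N_a(X):=N\left(\left(t^\eps X_\eps\right)_{\eps\in I}\right)
\]
has coefficients in $F$. We write $(a_i)\in H^1(F,\Z/\ell)$ for the Kummer class of $a_i$.

\begin{lemma}\label{lem:norm}
The form $N_a$ has a non-trivial zero over $F$ if and only if $(a_1)\cup\dots\cup(a_g)=0$ in $H^g(F,\Z/\ell)$.
\end{lemma}

\begin{proof}
For $\ell=2$, $N_a$ is the Pfister form $\bigotimes_i\langle1,-a_i\rangle$. It is isotropic if and only if it is hyperbolic, and by Elman and Lam \cite{EL} this happens if and only if $\{a_1,\dots,a_g\}=0$ in $K_g^M(F)/2$. By Voevodsky \cite{Voevodsky}, the map $K^M_g(F)/2\to H^g(F,\Z/2)$ is an isomorphism.

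For $\ell=g=3$, the matrices $t_1U$ and $t_2V$ generate over $F$ a cyclic algebra $B$ of degree $3$ with class $\pm(a_1)\cup(a_2)$. The form $N_a$ is
\[
\Nrd(b_0)+a_3\Nrd(b_1)+a_3^2\Nrd(b_2)-a_3\Trd(b_0b_1b_2),\qquad b_0,b_1,b_2\in B.
\]
After $b_2\mapsto a_3^{-1}b_2$, this is the norm of the Albert algebra obtained from $(B,a_3)$ by Tits' first construction. That norm is anisotropic if and only if $a_3\notin\Nrd(B^\times)$ (see \cite{McCrimmon}). By Merkurjev and Suslin \cite[Theorem 12.2]{MS}, we have $a_3\in\Nrd(B^\times)$ if and only if $[B]\cup(a_3)=0$.
\end{proof}

\subsection{The Siegel space}\label{sec:siegel}

We identify all the groups $H^1(A_\tau,\Z)$ with one lattice $H$, with basis
\[
e_i:n+\tau m\mapsto m_i,\qquad f_i:n+\tau m\mapsto n_i\qquad(1\le i\le g).
\]
Up to sign, this is a symplectic basis and the polarization has class $\omega:=\sum_ie_i\wedge f_i$. The class $\alpha_i$ is the reduction of $e_i$. We view $\H_g$ as the space of polarized Hodge structures on $H$, on which $\Sp(H_\R)=\Sp_{2g}(\R)$ acts transitively. The stabilizer of a point is $\mathrm U(g)$. It acts irreducibly on the tangent space, which is the space $\Sym_g(\C)$ of symmetric matrices with the action $X\mapsto uXu^T$.

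A {\it special subvariety} of $\H_g$ is an orbit $G(\R)^+\tau$, where $G$ is the Hodge group of $A_\tau$. There are countably many of these, and each is a closed, totally geodesic complex submanifold (see \cite{Moonen}). The Hodge group at every point of $G(\R)^+\tau$ is contained in $G$, and a point is Hodge generic if and only if it lies on no proper special subvariety. We require the following well-known fact.

\begin{lemma}\label{lem:nohypersurface}
For $g\ge3$, no special subvariety of $\H_g$ is a hypersurface.
\end{lemma}

\begin{proof}
The tangent space $T\subseteq\Sym_g(\C)$ of a totally geodesic complex submanifold is closed under $(X,Y)\mapsto X\overline YX$. Suppose that $T=\{X:\tr(XM)=0\}$ with $M\ne0$ symmetric. Using the action of $\mathrm U(g)$, we may assume that $M$ is diagonal with $M_{11}\neq0$. Write $E_{ij}$ for the elementary matrices. Then
\[
X:=E_{12}+E_{21}+E_{13}+E_{31}\qquad\text{and}\qquad Y:=E_{23}+E_{32}
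\]
lie in $T$, but $X\overline YX=2E_{11}$ does not.
\end{proof}

For a plane $W\subset H_\Q$ on which the symplectic form is non-degenerate, let $\H_W\cong\H_1\times\H_{g-1}$ be the locus on which $W$ is a Hodge substructure. This is a special subvariety with group $\Sp(W)\times\Sp(W^\perp)$. That group acts irreducibly on the complement $W\otimes W^\perp$ of its Lie algebra in $\mathfrak{sp}_{2g}$, so it is a maximal connected subgroup. Hence $\H_W$ is maximal among the proper special subvarieties. If $g\ge3$, then $\H_W$ determines $W$, which is the only Hodge substructure of rank $2$ at a very general point.

We also use the Andr\'e--Oort conjecture for $\Sp_{2g}(\Z)\backslash\H_g$, proved by Tsimerman \cite{Tsimerman}: among the images of special subvarieties which lie in a given closed algebraic subvariety, only finitely many are maximal.

\subsection{Torsion cycles}\label{sec:cycles}

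Let $X$ be a smooth projective complex variety with torsion-free integral cohomology, and let $J^2(X)=H^3(X,\R)/H^3(X,\Z)$ be its intermediate Jacobian. Torsion cycles on $X$ are homologically trivial, so the Abel--Jacobi map restricts to a homomorphism
\begin{equation}\label{eqn:bloch}
\CH^2(X)_{\mathrm{tors}}\longrightarrow J^2(X)_{\mathrm{tors}}=H^3(X,\Q/\Z).
\end{equation}
This is Bloch's map \cite{Bloch}. By Merkurjev and Suslin \cite[\S18]{MS}, it is injective and its image consists of the classes which vanish generically. Recall also that the Abel--Jacobi image of an algebraically trivial cycle lies in the subtorus of $J^2(X)$ defined by the largest Hodge substructure of $H^3(X,\Q)$ of type $\{(2,1),(1,2)\}$.

\section{Proof of Theorem \ref{thm:purity}}\label{sec:purity}

Let $\pi:\cA\to S$ be as in the theorem and fix a relatively ample line bundle $L$. The class $\alpha_i$ is given by a line bundle $P_i$ together with an isomorphism $P_i^{\otimes\ell}\cong\cO_\cA$. Set
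\[
P^\eps:=P_1^{\otimes\eps_1}\otimes\dots\otimes P_g^{\otimes\eps_g},\qquad \cV:=\bigoplus_{\eps\in I}P^\eps.
\]
If we substitute a local section of $P^\eps$ for each $X_\eps$, then by \eqref{eqn:monomials} every monomial of $N$ becomes a section of $\cO_\cA$. We thus obtain a form $N:\cV\to\cO_\cA$ of degree $\ell$. For $k\in\N$, it induces a homogeneous polynomial map of degree $\ell$
\begin{equation}\label{eqn:Nk}
N_k:\pi_*\left(\cV\otimes L^{\otimes k}\right)\longrightarrow\pi_*\left(L^{\otimes\ell k}\right).
\end{equation}

\begin{lemma}\label{lem:ranks}
The two sides of \eqref{eqn:Nk} are locally free of the same rank, and their formation commutes with base change.
\end{lemma}

\begin{proof}
On a geometric fiber, the bundles $P^\eps\otimes L^{\otimes k}$ and $L^{\otimes\ell k}$ are ample, so their higher cohomology vanishes. This gives local freeness and base change. By Riemann--Roch for abelian varieties \cite[\S16]{Mumford}, we have $\chi(M)=c_1(M)^g/g!$ for every line bundle $M$. Since $P^\eps$ is numerically trivial,
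\[
\chi\left(\cV\otimes L^{\otimes k}\right)=\ell^g\cdot k^g\chi(L)=\chi\left(L^{\otimes\ell k}\right).\qedhere
\]
\end{proof}

We next relate the zeros of the maps $N_k$ to the symbol.

\begin{lemma}\label{lem:zeros}
Let $s$ be a geometric point of $S$. Then $\alpha_1\cup\dots\cup\alpha_g$ vanishes generically on $\cA_s$ if and only if, for some $k\in\N$, there is a non-zero $v\in H^0(\cA_s,\cV\otimes L^{\otimes k})$ with $N_k(v)=0$.
\end{lemma}

\begin{proof}
Let $F$ be the function field of $\cA_s$. Choose a non-zero rational section $t_i$ of $P_i$ on $\cA_s$ and put $a_i:=t_i^{\otimes\ell}\in F^\times$. Then $\alpha_i$ restricts to $\pm(a_i)$ in $H^1(F,\Z/\ell)$. In the basis $(t^\eps)_{\eps\in I}$ of the generic fiber of $\cV$, the form $N$ equals $N_a$. By Lemma \ref{lem:norm}, the symbol therefore vanishes generically if and only if $N(w)=0$ for some non-zero rational section $w$ of $\cV$.

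Given such a $w$, let $\Delta$ be an effective divisor with $w\in H^0(\cA_s,\cV(\Delta))$. For large $k$ there is a non-zero section $h$ of $L^{\otimes k}(-\Delta)$. Then $v:=hw$ is regular and $N_k(v)=h^\ell N(w)=0$. Conversely, dividing $v$ by a non-zero rational section of $L^{\otimes k}$ gives $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
By Lemma \ref{lem:ranks}, after choosing bases locally on $S$, the map $N_k$ is given by $n$ forms of degree $\ell$ in $n$ variables with coefficients in $\cO_S$. Let $R_k$ be their resultant (see \cite{Jouanolou}). This is an integral polynomial in the coefficients, and it vanishes at a geometric point if and only if the forms have a common non-trivial zero there. A change of bases multiplies $R_k$ by a unit, so the equations $R_k=0$ define a closed subscheme $Z_k\subseteq S$. Since \eqref{eqn:Nk} commutes with base change, the claim follows from Lemma \ref{lem:zeros}.
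\end{proof}

\section{Proofs of Theorems \ref{thm:locus} and \ref{thm:griffiths}}\label{sec:main}

In this section $g\ge3$ and $\cZ:=\cZ_{g,\ell}$. We first record the points of $\cZ$ which come from elliptic quotients. For $n\in\N$, let $W_n\subset H_\Q$ be the plane spanned by $e_1$ and $e_2+\ell^nf_1$. These two vectors form a basis of $W_n\cap H$, and their symplectic product is $\pm\ell^n$.

\begin{lemma}\label{lem:NL}
We have $\H_{W_n}\subseteq\cZ$ for every $n\in\N$.
\end{lemma}

\begin{proof}
For $\tau\in\H_{W_n}$, the Hodge substructure $W_n\cap H$ is the pullback of $H^1(E,\Z)$ under a surjection $A_\tau\to E$ onto an elliptic curve. Both $\alpha_1$ and $\alpha_2$ come from $E$, and every class in $H^2(E,\Z/\ell)$ vanishes on the complement of a point.
\end{proof}

Let $\Gamma$ be the kernel of $\Sp_{2g}(\Z_{(\ell)})\to\Sp_{2g}(\Z/\ell)$. By weak approximation, $\Gamma$ is dense in $\Sp_{2g}(\R)$.

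\begin{lemma}\label{lem:Hecke}
The set $\cZ$ is stable under $\Gamma$.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma$ and $\tau\in\cZ$. Choose $m\equiv1\pmod\ell$ with $m\gamma H\subseteq H$. Then $m\gamma$ is a morphism from the Hodge structure $\tau$ to the Hodge structure $\gamma\tau$, so it is induced by an isogeny $A_{\gamma\tau}\to A_\tau$. As $m\gamma\equiv1\pmod\ell$, this isogeny pulls each $\alpha_i$ back to $\alpha_i$. Generic vanishing is preserved by pullback along a surjection.
\end{proof}

We can now describe $\cZ$. The perturbation argument for (1) is the usual one for Hodge loci in the Siegel space (compare \cite{CP}).

\begin{proof}[Proof of Theorem \ref{thm:locus}]
Let $S$ be the quotient of $\H_g$ by the principal congruence subgroup of level $4\ell$. It is a smooth connected variety which carries a projective universal abelian scheme, and the classes $\alpha_i$ are given by $\ell$-torsion sections of the dual abelian scheme. By Theorem \ref{thm:purity}, $\cZ$ is the preimage of $\bigcup_kZ_k$. Gabber's theorem, recalled in the introduction, shows that a very general diagonal matrix $\tau$ does not lie in $\cZ$. Hence $Z_k\ne S$, so each $Z_k$ is empty or of pure codimension one. This proves the first assertion. We call the resulting irreducible hypersurfaces of $\H_g$ the {\it components} of $\cZ$. By Lemma \ref{lem:NL}, there is at least one.

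(1) Let $\varphi$ be a non-constant holomorphic map from a disc to $\H_g$. It suffices to approximate each point $t_0$ with $\varphi'(t_0)\ne0$. Let $p$ be a smooth point of a component $D$. Since the isotropy representation is irreducible, there exists $h\in\Sp_{2g}(\R)$ such that $hp=\varphi(t_0)$ and $\varphi'(t_0)$ is not tangent to $hD$. A transversal intersection persists under small perturbations. So if $\gamma\in\Gamma$ is close to $h$, then $\varphi(t)\in\gamma D$ for some $t$ close to $t_0$. By Lemma \ref{lem:Hecke}, we have $\gamma D\subseteq\cZ$.

(2) By Lemma \ref{lem:nohypersurface}, a component is not contained in any proper special subvariety. It therefore meets each of the countably many such subvarieties in a proper analytic subset.

(3) By Lemma \ref{lem:NL} and Baire's theorem, each connected manifold $\H_{W_n}$ lies in a single component. Suppose that the components lie in finitely many orbits of $\Sp_{2g}(\Z_{(\ell)})$. Then there are a component $D$ and elements $\gamma_n\in\Sp_{2g}(\Z_{(\ell)})$ such that $\H_{\gamma_nW_n}\subseteq D$ for infinitely many $n$. Attach to a non-degenerate plane $W$ the $\ell$-adic valuation of the symplectic product of a basis of $W\cap(H\otimes\Z_{(\ell)})$. This number is invariant under $\Sp_{2g}(\Z_{(\ell)})$, and it equals $n$ for $\gamma_nW_n$. Since $\H_W$ determines $W$, the loci $\H_{\gamma_nW_n}$ have pairwise distinct images in $\Sp_{2g}(\Z)\backslash\H_g$. By Subsection \ref{sec:siegel}, each image is a maximal special subvariety of the algebraic hypersurface below $D$. This contradicts the Andr\'e--Oort theorem.
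\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:griffiths}]
Write $A:=A_\tau$. The class $\sigma:=\frac1\ell e_1\wedge e_2\wedge e_3\in H^3(A,\Q/\Z)$ has order $\ell$, and it vanishes generically because $\tau\in\cZ$. By Subsection \ref{sec:cycles}, it is the image under \eqref{eqn:bloch} of a homologically trivial cycle $z\in\CH^2(A)$ of order $\ell$.

Suppose that $z$ is algebraically trivial. Since $\tau$ is Hodge generic, $H^3(A,\Q)$ is the sum of $\omega\wedge H_\Q$ and the primitive cohomology, which is irreducible and has a non-zero $(3,0)$-part. Hence $\sigma$ lies in the subtorus of $J^2(A)$ defined by $\omega\wedge H_\Q$.

We claim that for every non-zero $\beta\in H/\ell H$
\begin{equation}\label{eqn:annihilator}
\left\{v\in H/\ell H:\ v\wedge\omega\wedge\beta=0\right\}=\langle\beta\rangle.
\end{equation}
The group $\Sp_6(\Z/\ell)$ is transitive on non-zero vectors, so we may take $\beta=e_1$. Then $\omega\wedge\beta=(e_2\wedge f_2+e_3\wedge f_3)\wedge e_1$. Its products with $f_1,e_2,f_2,e_3,f_3$ are non-zero and involve disjoint sets of basis vectors of the fourth exterior power. This proves \eqref{eqn:annihilator}.

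In particular, $\beta\mapsto\omega\wedge\beta$ is injective modulo $\ell$, so $\omega\wedge H$ is saturated at $\ell$ in $H^3(A,\Z)$. The points of order $\ell$ on the subtorus are therefore of the form $\frac1\ell\omega\wedge\beta$, and we obtain $e_1\wedge e_2\wedge e_3\equiv\omega\wedge\beta\pmod\ell$ for some $\beta\neq0$. The left-hand side is annihilated by $e_1$, $e_2$, and $e_3$, which contradicts \eqref{eqn:annihilator}. So $z$ has order $\ell$ in $\Griff^2(A)$. The last assertion follows from Theorem \ref{thm:locus} (1) and (2).
\end{proof}

\section{Examples}\label{sec:examples}

We first compute the locus $Z_1$ for $\ell=2$ and use it to exhibit a threefold to which Theorem \ref{thm:griffiths} applies. We then return to products of elliptic curves.

\subsection{The first resultant for $\ell=2$}

Let $L$ be the line bundle on $A_\tau$ with section $\theta(z):=\theta(z,\tau)$. For $\eps\in I$, the quotient $\theta(z+\frac\eps2)/\theta(z)$ is multiplied by $(-1)^{\eps^Tm}$ under $z\mapsto z+n+\tau m$. Hence $H^0(A_\tau,P^\eps\otimes L)$ is spanned by $\theta(z+\frac\eps2)$. A basis of $H^0(A_\tau,L^{\otimes2})$ is given by
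\[
\Theta_\delta(z):=\sum_{n\in\Z^g+\frac\delta2}e^{2\pi in^T\tau n+4\pi in^Tz}\qquad(\delta\in I).
\]
Writing the square of the theta series as a sum over pairs $(n,n')$ and passing to $n+n'$ and $n-n'$ gives
\begin{equation}\label{eqn:addition}
\theta\left(z+\tfrac\eps2\right)^2=\sum_{\delta\in I}(-1)^{\eps^T\delta}\,\Theta_\delta(0)\,\Theta_\delta(z).
\end{equation}
Summing over $\eps$ yields \eqref{eqn:squares}. The map $N_1$ has a non-trivial zero if and only if the $2^g$ functions \eqref{eqn:addition} are linearly dependent. As the matrix $((-1)^{\eps^T\delta})$ is invertible, this happens precisely if $\prod_{\delta}\Theta_\delta(0)=0$.

Now let $J$ be the Jacobian of the genus $3$ curve $y^2=x^7-x-1$. The polynomial $x^7-x-1$ has Galois group $S_7$ \cite{Osada}, so $\operatorname{End}(J_\C)=\Z$ by Zarhin's theorem \cite{Zarhin}. Since $\dim J$ is odd, the Hodge group of $J$ is then $\Sp_6$ \cite{Ribet}. A hyperelliptic curve of genus $3$ has a vanishing even theta constant, and $\Sp_6(\Z)$ is transitive on even characteristics. We may thus choose a period matrix $\Omega$ of $J$ with $\theta(0,\Omega)=0$. Then $\tau:=\frac12\Omega$ is Hodge generic and satisfies $\Theta_0(0)=0$, so it lies in $\cZ_{3,2}$ by Lemma \ref{lem:zeros}. The threefold $A_\tau$ is isogenous to $J$, hence is defined over $\overline\Q$, and $\Griff^2(A_\tau)$ has an element of order $2$.

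\subsection{Products of elliptic curves}

If two of the curves $E_i$ are isogenous, then the symbol on $E_1\times\dots\times E_g$ may vanish because of an additional divisor class. It may also vanish when no proper subset of the curves is related in any way.

\begin{proposition}\label{prop:gabber}
Let $g\ge3$. There exist complex elliptic curves $E_1,\dots,E_g$, any $g-1$ of which have algebraically independent $j$-invariants, and non-zero classes $\alpha_i\in H^1(E_i,\Z/\ell)$ such that $\alpha_1\cup\dots\cup\alpha_g$ vanishes generically on $E_1\times\dots\times E_g$.
\end{proposition}

\begin{proof}
Identify $\H_1^g$ with the diagonal matrices in $\H_g$ and fix $\tau_0\in\H_1^g$. Let $p$ be a smooth point of a component $D$ of $\cZ_{g,\ell}$. The elements $h\in\Sp_{2g}(\R)$ with $hp=\tau_0$ form a coset of the connected group $\mathrm U(g)$. For each $i$, those $h$ for which $\frac{\partial}{\partial\tau_{ii}}$ is tangent to $hD$ form a real analytic subset, which is proper by the irreducibility of the isotropy representation. So we may choose $h$ such that none of these $g$ vectors is tangent to $hD$.

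For $\gamma\in\Gamma$ close to $h$, the intersection $\gamma D\cap\H_1^g$ then contains a smooth connected piece of a hypersurface on which any $g-1$ of the $\tau_{ii}$ are coordinates. By Baire's theorem, this piece contains a point at which any $g-1$ of the numbers $j(\tau_{ii})$ are algebraically independent over $\Q$. This point lies in $\cZ_{g,\ell}$ by Lemma \ref{lem:Hecke}.
\end{proof}

\end{document}
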